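\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage[shortlabels]{enumitem}
\usepackage[UKenglish]{babel}
\usepackage{microtype}
\usepackage[colorlinks=false, pdfborder={0 0 0}]{hyperref}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Dentability and Lipschitz functions on dual spaces]{The Radon--Nikod\'ym property and Fr\'echet differentiability of Lipschitz functions on the dual}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
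We prove that a Banach space has the Radon--Nikod\'ym property if and only if every weak$^*$ lower semicontinuous Lipschitz function on its dual is Fr\'echet differentiable on a dense set. This removes convexity from Collier's theorem, in the way that Preiss's theorem removes it from the definition of Asplund space, and it applies to spaces such as $\ell_\infty$ and $B(\ell_2)$. The result has a local form, which characterises Radon--Nikod\'ym sets, Radon--Nikod\'ym operators and, more generally, dentable linear maps on convex sets. In the absence of dentability we find nowhere differentiable Lipschitz functions which are even weak$^*$ continuous on bounded sets. The argument needs neither a smooth norm nor a separable reduction, and it contains a short proof of Preiss's theorem. We also obtain a mean value estimate and a smooth variational principle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

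The Radon--Nikod\'ym property (RNP) is tied to the differentiation of convex functions by two classical dualities, see~\cite{B83,Ph93}. The dual $Z^*$ has the RNP exactly when $Z$ is Asplund, that is, when continuous convex functions on $Z$ are densely Fr\'echet differentiable. Collier~\cite{C76} showed that a space $X$ has the RNP exactly when the same holds for the continuous weak$^*$ lower semicontinuous convex functions on $X^*$. A G\^ateaux version, again for convex functions, is due to Bachir and Daniilidis~\cite{BD00}. Preiss~\cite{P90} proved that in the first duality convex functions can be replaced by Lipschitz ones. Our aim is to do this for the second.

\begin{theorem}\label{th:space}
For a Banach space $X$ the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ has the RNP;
\item every locally Lipschitz real function on an open set $U\subset X^*$ which is weak$^*$ lower semicontinuous on bounded sets is Fr\'echet differentiable on a dense subset of $U$, with derivative in $X$;
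\item every Lipschitz real function on $X^*$ which is weak$^*$ continuous on bounded sets has a point of Fr\'echet differentiability.
\end{enumerate}
\end{theorem}

Preiss's theorem gives (ii) when $X^*$ is Asplund. Combined with Goldstine's theorem, it also gives (iii) when $X$ is itself a dual space with the RNP. As far as we know, (ii) is new already for $X^*=\ell_\infty$ and $X^*=B(\ell_2)$. These spaces carry continuous seminorms which are nowhere G\^ateaux differentiable. Statement (ii) covers, for instance, the distance to an arbitrary weak$^*$ closed set.

We will derive Theorem~\ref{th:space} from a result on maps. Following Garc\'ia-Lirola and Raja~\cite{GR18}, a map $F$ from a set $C\subset X$ into a metric space is called \emph{dentable} if each nonempty bounded $A\subset C$ has nonempty open slices on which the oscillation of $F$ is as small as we wish. Thus a closed convex set has the RNP when its identity map is dentable, and the dentable bounded operators are the Radon--Nikod\'ym operators~\cite[Corollary~2.2]{GR18}. The basic theorem of that paper~\cite[Theorem~2.7]{GR18} states that, for a uniformly continuous dentable map and a bounded set $A$, most functionals are strongly slicing. For a linear map this is a differentiability statement about the support function
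\[ s_A(z)=\sup\{z(a):a\in A\},\qquad z\in X^*. \]
The next definition provides the nonconvex substitute for support functions.

\begin{definition}
Let $C\subset X$ be nonempty and bounded. A function $f\colon X^*\to\R$ is \emph{$C$-Lipschitz} if $f(z)-f(z')\le s_C(z-z')$ for all $z,z'\in X^*$.

Given a bounded operator $S\colon E\to Z$, a function $f\colon Z\to\R$ is \emph{$S$-differentiable} at $x\in Z$ if $w\mapsto f(x+Sw)$ is Fr\'echet differentiable at $0\in E$.
\end{definition}

\begin{theorem}\label{th:main}
Let $C\subset X$ be a nonempty bounded closed convex set and let $T\colon X\to Y$ be a bounded linear operator. The following are equivalent:
\begin{enumerate}[(i)]
\item the restriction $T|_C$ is dentable;
\item every $C$-Lipschitz function which is weak$^*$ lower semicontinuous on bounded sets is $T^*$-differentiable on a dense subset of $X^*$;
\item every $C$-Lipschitz function which is weak$^*$ continuous on bounded sets is $T^*$-differentiable at some point.
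\end{enumerate}
\end{theorem}

When $T$ is the identity this characterises the sets with the RNP by Fr\'echet differentiability, and when $C=B_X$ it characterises the Radon--Nikod\'ym operators. We do not treat nonlinear dentable maps. The classical witnesses of non-dentability are of no use for $(iii)\Rightarrow(i)$, since $s_A$ is weak$^*$ continuous on bounded sets only if $A$ is relatively compact.

Let us say what the proof of $(i)\Rightarrow(ii)$ owes to earlier work. The principle that a maximal directional derivative forces Fr\'echet differentiability goes back to Fitzpatrick~\cite{F84}. From Preiss~\cite{P90} we take two ideas. One is to almost maximise directional derivatives over a decreasing sequence of sets defined by conditions on difference quotients. The other is to balance a gain in the derivative against the square of a deviation of those quotients. See also the account by Dor\'e and Maleva~\cite{DM11}, the proof with slices of Lindenstrauss and Preiss~\cite{LP00}, and the variational proofs and maximal function estimates in~\cite{LPT12}. Those proofs rely on a Fr\'echet smooth norm or bump, or on G\^ateaux derivatives in a separable space, and none of these is available here. The new step is to take slices for an auxiliary function of the \emph{direction}, namely the supremum of the admissible directional derivatives. We show that this function is a sup-min of difference quotients of $f$, so that it inherits weak$^*$ lower semicontinuity.

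Section~\ref{sec:2} uses dentability to get an approximate one-sided form of differentiability. Section~\ref{sec:3} turns this into true differentiability, by a reduction valid in every Banach space. In Section~\ref{sec:4} we build nowhere differentiable functions and complete the proofs of Theorems~\ref{th:space} and~\ref{th:main}. Section~\ref{sec:5} collects consequences and examples. All spaces are real, and topological terms refer to the norm unless we say otherwise. For $f\colon Z\to\R$ and $\tau\neq0$ we write
\[ Q_f(x,e,\tau)=\frac{f(x+\tau e)-f(x)}{\tau},\qquad f'(x;e)=\lim_{\tau\to0}Q_f(x,e,\tau). \]
The limit is two-sided. Inequalities and suprema involving $f'(x;e)$ refer only to those pairs $(x,e)$ for which it exists.

\section{Slices and almost differentiability}\label{sec:2}

In this section and the next one, $S\colon E\to Z$ is a bounded operator between Banach spaces.

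\begin{definition}
A function $H\colon Z\to\R$ is \emph{almost $S$-superdifferentiable} if for every nonempty open set $U\subset Z$ and every $\varepsilon>0$ there are $u\in U$ and $p\in E^*$ such that
\[ H(u+Sw)\le H(u)+p(w)+\varepsilon\norm{w}\quad\text{for all sufficiently small } w\in E. \]
\end{definition}

For a Lipschitz function $H$ on $Z$ and a nonempty open set $U$, put
\[ L_{H,U}(v)=\sup\{Q_H(y,v,\tau):\tau>0,\ [y,y+\tau v]\subset U\}. \]
The fundamental theorem of calculus shows that $L_{H,U}(v)=\sup\{H'(y;v):y\in U\}$. By subdividing segments we also have, for any $R>\norm{v}$,
\begin{equation}\label{eq:L}
L_{H,U}(v)=\sup\{Q_H(y,v,\tau):y\in U,\ 0<\tau R<\dist(y,Z\setminus U)\}.
\end{equation}
Taking $R$ large and using $Q_H(y,v+v',\tau)=Q_H(y,v,\tau)+Q_H(y+\tau v,v',\tau)$, we see that $L_{H,U}$ is sublinear. Its Lipschitz constant does not exceed that of $H$.

The following lemma is a form of the standard argument for almost Fr\'echet differentiability, compare~\cite{LP00,LPT12}.

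\begin{lemma}\label{lemma:slice}
Let $L=L_{H,U}$ and let $A\subset Z^*$ be a bounded set such that $L(v)=\sup_{q\in A}q(v)$ for all $v\in Z$. Suppose that, for some $v\in Z$ and $\gamma>0$, the slice $A_0=\{q\in A:q(v)>L(v)-\gamma\}$ satisfies $\diam S^*(A_0)\le\varepsilon$, where $\varepsilon>0$. Then there are $u\in U$ and $p\in E^*$ such that $H(u+Sw)\le H(u)+p(w)+2\varepsilon\norm{w}$ for all small $w$.
\end{lemma}

\begin{proof}
Take $p\in S^*(A_0)$ and $K>0$ with $K\gamma\ge\norm{S}\diam A$. Given $w\in E$, put $t=K\norm{w}$. Considering separately $q\in A_0$ and $q\in A\setminus A_0$, we get
\[ L(tv+Sw)\le tL(v)+p(w)+\varepsilon\norm{w}. \]
Choose $u\in U$ with $H'(u;v)>L(v)-\varepsilon/K$. If $w$ is small, then
\[ H(u+Sw)-H(u-tv)\le L(tv+Sw),\qquad H(u)-H(u-tv)\ge tL(v)-\varepsilon\norm{w}. \]
It remains to subtract these inequalities.
\end{proof}

\begin{proposition}\label{prop:almost}
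Let $C$ and $T$ be as in Theorem~\ref{th:main}, with $T|_C$ dentable. If $H\colon X^*\to\R$ is $C$-Lipschitz and weak$^*$ lower semicontinuous on bounded sets, then $H$ is almost $T^*$-superdifferentiable.
\end{proposition}

\begin{proof}
Fix a nonempty open set $U$. By~\eqref{eq:L}, the sublinear function $L_{H,U}$ is weak$^*$ lower semicontinuous on bounded sets, hence on $X^*$ by the Krein--\v Smulian theorem. Moreover $L_{H,U}\le s_C$. Therefore $L_{H,U}=s_A$ for some nonempty closed convex set $A\subset C$. This set has slices, determined by elements of $X^*$, whose images under $T$ have arbitrarily small diameter. Now apply Lemma~\ref{lemma:slice} with $Z=X^*$ and $S=T^*$, regarding $A$ as a subset of $X^{**}$.
\end{proof}

\section{From almost differentiability to differentiability}\label{sec:3}

By an \emph{envelope} of a Lipschitz function $f\colon Z\to\R$ we mean a function of the form
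\begin{equation}\label{eq:env}
H(e)=\sup_{(x,t)\in\mathcal A}\ \min_{t\le\tau\le Nt}Q_f(x,e,\tau),\qquad e\in Z,
\end{equation}
where $N\ge1$ and $\mathcal A\subset Z\times(0,\infty)$ is nonempty. It is finite, and its Lipschitz constant does not exceed that of $f$. The goal of this section is the following result.

\begin{theorem}\label{th:reduction}
Let $f\colon Z\to\R$ be a Lipschitz function all of whose envelopes are almost $S$-superdifferentiable. Then for every nonempty open set $W\subset Z$, every $v\in Z$ and every $\varepsilon>0$ there is $x\in W$ at which $f$ is $S$-differentiable and
\[ \liminf_{\tau\to0}Q_f(x,v,\tau)>L_{f,W}(v)-\varepsilon. \]
\end{theorem}

We need two facts about functions of one variable. For a Lipschitz function $\varphi$ on $[a,b]$ and $\xi\in[a,b]$, let
\[ M_\varphi(\xi)=\sup\left\{\frac{|\varphi(\tau)-\varphi(\xi)|}{|\tau-\xi|}:\tau\in[a,b],\ \tau\ne\xi\right\}. \]

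\begin{lemma}\label{lemma:max}
If $\varphi\colon[a,b]\to\R$ is $4$-Lipschitz, then
\[ \int_a^b M_\varphi^2\le 64\int_a^b(\varphi')^+ +32\,(\varphi(a)-\varphi(b)). \]
If moreover $\varphi(a)=\varphi(b)$, then there is $\xi\in(a,b)$ such that $\varphi'(\xi)$ exists and $\varphi'(\xi)\ge M_\varphi(\xi)^2/64$.
\end{lemma}

\begin{proof}
The function $M_\varphi$ is bounded by the larger of the two one-sided Hardy--Littlewood maximal functions of $|\varphi'|$. Each of these has $L_2$ norm at most $2\norm{\varphi'}_2$, see~\cite{HL30}. Hence $\int M_\varphi^2\le8\int|\varphi'|^2\le32\int|\varphi'|$, and the inequality follows from $|\varphi'|=2(\varphi')^+-\varphi'$. If $\varphi(a)=\varphi(b)$, it yields a differentiability point $\xi\in(a,b)$ with $M_\varphi(\xi)^2\le64\varphi'(\xi)^+$. Since $|\varphi'(\xi)|\le M_\varphi(\xi)$, the derivative $\varphi'(\xi)$ cannot be negative.
\end{proof}

\begin{lemma}\label{lemma:end}
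Let $0<\sigma\le1$ and $0<t\le R$. Let $\varphi\colon[t,R]\to\R$ be continuous, with $\varphi(t)\le4t$ and $\varphi(\tau)\ge-\sigma\tau/8$ for all $\tau$. Then there is $b\in[t,R]$ such that $b\le40t/\sigma$ and
\[ \varphi(\tau)-\varphi(b)\ge-\tfrac{\sigma}{4}(\tau-b)\quad\text{for } b\le\tau\le R. \]
\end{lemma}

\begin{proof}
Let $b$ minimise $\varphi(\tau)+\sigma\tau/4$ on $[t,R]$. Comparison with $\tau=t$ gives $\sigma b/8\le5t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:reduction}]
We may assume that $f$ is $1$-Lipschitz, $\norm{S}\le1$ and $\norm{v}\le1$. We write $Q$ for $Q_f$. Note that $Q(x,e,\tau)$ is $1$-Lipschitz in $e$ and $2/|\tau|$-Lipschitz in $x$. Put
\[ \sigma_k=10^{-5}2^{-k},\qquad c_0=0,\qquad c_{k+1}=c_k+11\sigma_k, \]
so that $c_k<1/4000$ for all $k$.

We will choose vectors $x_k,u_k\in Z$ for which $m_k=f'(x_k;u_k)$ exists, open balls $B_k$ centred at $x_k$ of radius at most $2^{-k}$, and numbers $r_k>0$ and $0<\beta_k\le\sigma_k^3/2$. With them we associate
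\begin{gather*}
\eta_k=\sigma_k^2\beta_k,\qquad U_k=\{e\in Z:\norm{e-u_k}<\beta_k\},\\
D_k(y)=\sup_{0<|\tau|\le r_k}\big(m_k-Q(y,u_k,\tau)\big)^+,\qquad G_k=\{y\in B_k:D_k(y)<\sigma_k\}.
\end{gather*}
The function $D_k$ is lower semicontinuous. We require that, for $k\ge0$,
\begin{enumerate}
\item[(a$_k$)] $x_k\in G_k$;
\item[(b$_k$)] $f'(y;e)\le m_k+\sigma_k^3+c_kD_k(y)^2$ for $y\in B_k$ and $e\in U_k$;
\end{enumerate}
and that, for $k\ge1$,
\begin{enumerate}
\item[(c$_k$)] there is $p_k\in E^*$ with $\norm{p_k}\le2$ such that $f'(y;u_k+Sw)\le m_k+p_k(w)+\eta_k$ for $y\in G_k$ and $\norm{w}<\beta_k$;
\item[(d$_k$)] $\overline{G_k}\subset G_{k-1}$, $\ \eta_k\le\eta_{k-1}/2$, $\ \norm{u_k-u_{k-1}}\le\eta_{k-1}$ and $m_k\ge m_{k-1}-2\eta_{k-1}$.
\end{enumerate}

To start, let $u_0=v$ and take $0<\beta_0\le\sigma_0^3/2$ with $7\beta_0<\varepsilon$. Choose $x_0\in W$ with $m_0=f'(x_0;v)>L_{f,W}(v)-\beta_0$. Take $B_0\subset W$, and take $r_0$ so small that (a$_0$) holds. If $y\in B_0$ and $e\in U_0$, then $f'(y;e)\le L_{f,W}(e)\le m_0+2\beta_0$, which gives (b$_0$).

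By the conditions (d$_j$), all the vectors of $U_k$ will have norm at most $3/2$, and so $|m_k|\le3/2$. For this reason the functions $\varphi$ and $\psi$ used below are $4$-Lipschitz.

Suppose that stage $k$ has been constructed. We omit the index $k$ from $\sigma$, $c$, $u$, $m$, $r$, $\beta$, $\eta$, $B$, $U$, $D$ and $G$, and we put $N=40/\sigma$.

\smallskip
\emph{Step 1. Near a point of $G$ only small scales matter.}
Let $x\in G$ and $0<\rho\le r$. There is a closed ball $V(x,\rho)\subset B$ of positive radius, centred at $x$, such that
\[ Q(y,u,\tau)\ge m-\tfrac12(\sigma+D(x))\quad\text{for } y\in V(x,\rho)\text{ and }\rho\le|\tau|\le r. \]
Consequently, if $y\in V(x,\rho)$ and $Q(y,u,\tau)\ge m-d$ for $0<|\tau|\le\rho$, then
\begin{equation}\label{eq:local}
y\in G\ \text{ if } d<\sigma,\qquad D(y)\le d\ \text{ if } d\ge\sigma.
\end{equation}
If here $d=\sigma/2+M$ with $M\ge0$, we claim that
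\begin{equation}\label{eq:alt}
y\in G,\quad\text{or else}\quad M>0\ \text{ and }\ f'(y;e)\le m-5\beta+\frac{M^2}{128}\ \text{ for } e\in U.
\end{equation}
Indeed, if $y\notin G$, then~\eqref{eq:local} gives $M\ge\sigma/2$ and $D(y)\le2M$. Thus $\sigma^3+5\beta\le4\sigma^3\le16\sigma M^2$. The claim follows from (b$_k$), because $16\sigma+4c<1/128$.

\smallskip
\emph{Step 2. The function $h(e)=\sup\{f'(y;e):y\in G\}$ agrees on $U$ with an envelope of $f$.}
Let $\mathcal A$ be the set of all pairs $(x,t)$ such that
\[ \min_{t\le\tau\le Nt}Q(x,e,\tau)\le h(e)\quad\text{for every } e\in U, \]
where $\sup\emptyset=-\infty$. We will show:
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{if } x\in G,\ e_0\in U\text{ and } f'(x;e_0)\ge m-2\beta,\\
\text{then } (x,t)\in\mathcal A\text{ for all small } t>0.
\end{gathered}
\end{equation}
Let us check that this suffices. Applied to $(x_k,u)$, it shows that $\mathcal A\neq\emptyset$ and that the envelope $H$ given by~\eqref{eq:env} satisfies $H(u)\ge m$. Hence $H\ge m-\beta$ on $U$. Now let $x\in G$ and $e_0\in U$. The inequality $f'(x;e_0)\le H(e_0)$ is trivial if $f'(x;e_0)<m-2\beta$, and otherwise it follows from~\eqref{eq:claim} on letting $t\to0$. So $h\le H$ on $U$, while $H\le h$ on $U$ by the definition of $\mathcal A$.

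To prove~\eqref{eq:claim}, choose $0<\rho\le r$ such that $Q(x,e_0,\tau)\ge m-3\beta$ for $0<|\tau|\le2\rho$. Then
\begin{equation}\label{eq:five}
Q(x,e,\tau)\ge m-5\beta\quad\text{for } e\in U\text{ and } 0<|\tau|\le2\rho.
\end{equation}
Let $t$ be so small that $Nt\le\rho$ and the radius of $V(x,\rho)$ exceeds $2Nt$. Fix $e\in U$. Since $5\beta\le\sigma/8$, Lemma~\ref{lemma:end} applies to $f(x+\tau e)-f(x)-m\tau$ on $[t,2\rho]$. It gives $b\in[t,Nt]$ such that
\begin{equation}\label{eq:right}
f(x+\tau e)-f(x+be)\ge(m-\sigma/4)(\tau-b)\quad\text{for } b\le\tau\le2\rho.
\end{equation}
Put $\mu=Q(x,e,b)\ge m-5\beta$ and apply Lemma~\ref{lemma:max} to $\psi(\tau)=f(x+\tau e)-\mu\tau$ on $[0,b]$. We obtain $\xi\in(0,b)$ such that $y=x+\xi e\in V(x,\rho)$ and $M=M_\psi(\xi)$ satisfy
\begin{equation}\label{eq:gain}
f'(y;e)\ge\mu+\frac{M^2}{64}\ge m-5\beta+\frac{M^2}{64}.
\end{equation}

Let $0<|\tau|\le\rho$. The interval with endpoints $\xi$ and $\xi+\tau$ lies in $[-2\rho,2\rho]$. Over its intersection with $[0,b]$, the slope of $s\mapsto f(x+se)$ is at least $\mu-M$. The remaining part, if any, has $0$ or $b$ as an endpoint, and there the slope is at least $m-\sigma/4$ by~\eqref{eq:five} or~\eqref{eq:right}. Hence $Q(y,e,\tau)\ge m-\sigma/4-M$, and so $Q(y,u,\tau)\ge m-\sigma/2-M$. Thus~\eqref{eq:alt} applies, and~\eqref{eq:gain} excludes its second alternative. We conclude that $y\in G$ and
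\[ h(e)\ge f'(y;e)\ge\mu\ge\min_{t\le\tau\le Nt}Q(x,e,\tau), \]
which proves~\eqref{eq:claim}.

\smallskip
\emph{Step 3. The next stage.}
The envelope $H$ is almost $S$-superdifferentiable. So there are $u_{k+1}$ with $\norm{u_{k+1}-u}<\eta$, a functional $p_{k+1}\in E^*$ and a positive number $\beta_{k+1}\le\min\{\beta/2,\sigma_{k+1}^3/2\}$ such that
\begin{equation}\label{eq:super}
H(u_{k+1}+Sw)\le H(u_{k+1})+p_{k+1}(w)+\tfrac12\sigma_{k+1}^2\norm{w}\quad\text{for }\norm{w}<\beta_{k+1}.
\end{equation}
As $H$ is $1$-Lipschitz, $\norm{p_{k+1}}\le2$. Also $U_{k+1}\subset U$ and $\eta_{k+1}\le\eta/2$. By Step~2 there is $x_{k+1}\in G$ with
\begin{equation}\label{eq:near}
m_{k+1}=f'(x_{k+1};u_{k+1})>H(u_{k+1})-\eta_{k+1}/2.
\end{equation}
Since $H(u_{k+1})\ge H(u)-\eta\ge m-\eta$, we have $m_{k+1}\ge m-2\eta$. Choose $r_{k+1}\le r$ so small that $D_{k+1}(x_{k+1})<\sigma_{k+1}$, and choose $B_{k+1}\subset V(x_{k+1},r_{k+1})$. This gives (a$_{k+1}$).

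Let $y\in\overline{B_{k+1}}$. For $0<|\tau|\le r_{k+1}$ we have
\[ Q(y,u,\tau)\ge m_{k+1}-D_{k+1}(y)-\eta\ge m-d,\quad\text{where } d=D_{k+1}(y)+3\eta. \]
Suppose first that $d<\sigma$. This is the case for every $y\in\overline{G_{k+1}}$, because then $D_{k+1}(y)\le\sigma/2$. By~\eqref{eq:local} we have $y\in G$, which completes the proof of (d$_{k+1}$). Moreover $f'(y;e)\le H(e)$ for $e\in U_{k+1}$. Together with~\eqref{eq:super} and~\eqref{eq:near}, this gives (c$_{k+1}$). It also gives (b$_{k+1}$) at $y$, since on $U_{k+1}$ we have
\[ H\le m_{k+1}+\eta_{k+1}/2+\beta_{k+1}\le m_{k+1}+\sigma_{k+1}^3. \]
Suppose now that $d\ge\sigma$. Then $D_{k+1}(y)\ge\sigma/2$, and~\eqref{eq:local} yields $D(y)\le d\le(1+\sigma)D_{k+1}(y)$. For $e\in U_{k+1}$, condition (b$_k$) and the inequality $2\eta\le\sigma^3$ give
\[ f'(y;e)\le m_{k+1}+2\sigma^3+(c+3\sigma)D_{k+1}(y)^2\le m_{k+1}+(c+11\sigma)D_{k+1}(y)^2. \]
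So (b$_{k+1}$) holds in both cases, and the construction is complete.

\smallskip
\emph{Step 4. The limit point.}
The sequence $(x_k)$ converges to a point $x$ which belongs to $\overline{G_{k+1}}\subset G_k$ for every $k$. In particular $x\in W$. For $j\ge k$ we have $\norm{u_j-u_k}\le2\eta_k$ and $m_j\ge m_k-4\eta_k$. Since $x\in G_j$, it follows that $Q(x,u_k,\tau)\ge m_k-6\eta_k-\sigma_j$ for $0<|\tau|\le r_j$. Therefore
\begin{equation}\label{eq:liminf}
\liminf_{\tau\to0}Q(x,u_k,\tau)\ge m_k-6\eta_k\quad\text{for every } k.
\end{equation}
The case $k=0$ gives the inequality in the statement.

It remains to prove differentiability. Fix $k\ge1$, omit this index as before, and write $p=p_k$. By~\eqref{eq:liminf} there is $0<\rho\le r$ such that $Q(x,u,\tau)\ge m-7\eta$ for $0<|\tau|\le2\rho$. Given $w\in E\setminus\{0\}$, put $t=3\norm{w}/\beta$ and $\chi(\tau)=(1-|\tau|/t)^+$, and define
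\[ \gamma(\tau)=x+\tau u+\chi(\tau)Sw,\qquad \varphi(\tau)=f(\gamma(\tau))-f(x)-m\tau-\chi(\tau)p(w). \]
We assume that $w$ is so small that $Nt\le\rho$ and $\gamma([-Nt,Nt])\subset V(x,\rho)$. Our task is to estimate $\varphi(0)=f(x+Sw)-f(x)-p(w)$.

For $t\le\tau\le2\rho$, both $\varphi(\tau)$ and $-\varphi(-\tau)$ are at least $-7\eta\tau$. Applying Lemma~\ref{lemma:end} to these two functions, we get $a\in[-Nt,-t]$ and $b\in[t,Nt]$ such that the slope of $\varphi$ is at least $-\sigma/4$ over each interval $[b,\tau]$ with $b<\tau\le2\rho$, and over each interval $[\tau,a]$ with $-2\rho\le\tau<a$. Note also that
\begin{equation}\label{eq:ends}
\varphi(a)\le7\eta Nt,\qquad\varphi(b)\ge-7\eta Nt.
\end{equation}

Let $M_\varphi$ be computed on $[a,b]$. Take a differentiability point $\xi\in(a,b)\setminus\{0,t,-t\}$ of $\varphi$, and put $y=\gamma(\xi)$ and $w_\xi=\chi'(\xi)w$. Then $\norm{w_\xi}\le\beta/3$. Since $\gamma$ is affine near $\xi$,
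\[ \varphi'(\xi)=f'(y;u+Sw_\xi)-m-p(w_\xi). \]
Let $0<|\tau|\le\rho$. Splitting the interval at $a$ or $b$ as in Step~2, we see that the slope $(\varphi(\xi+\tau)-\varphi(\xi))/\tau$ is at least $-\sigma/4-M_\varphi(\xi)$. This slope differs from $Q(y,u,\tau)-m$ by at most $(\norm{Sw}+|p(w)|)/t\le\beta$. Hence
\[ Q(y,u,\tau)\ge m-\sigma/2-M_\varphi(\xi), \]
and~\eqref{eq:alt} applies. If $y\in G$, then $\varphi'(\xi)\le\eta$ by (c$_k$). Otherwise $\varphi'(\xi)\le M_\varphi(\xi)^2/128$, because $|p(w_\xi)|\le\beta$. Thus
\[ (\varphi')^+\le\eta+\frac{M_\varphi^2}{128}\quad\text{almost everywhere on } [a,b]. \]
Let $I=\int_a^b(\varphi')^+$. Integrating, and using Lemma~\ref{lemma:max} and~\eqref{eq:ends}, we obtain
\[ I\le2\eta Nt+\tfrac12I+\tfrac72\eta Nt, \]
that is, $I\le11\eta Nt$. Since $\varphi(b)-I\le\varphi(0)\le\varphi(a)+I$, we conclude that
\[ |f(x+Sw)-f(x)-p_k(w)|\le18\eta Nt=2160\,\sigma_k\norm{w} \]
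for all small $w$. As this holds for every $k\ge1$, the sequence $(p_k)$ is Cauchy in $E^*$, and its limit is the Fr\'echet derivative of $w\mapsto f(x+Sw)$ at $0$.
\end{proof}

\section{Characterisations of dentability by Lipschitz functions}\label{sec:4}

The construction of nowhere differentiable functions rests on a finite-dimensional approximation. Let $V$ be a finite-dimensional normed space and let $F\subset V^*$ be finite and nonempty. As before, $f\colon V\to\R$ is $F$-Lipschitz if $f(y)-f(z)\le s_F(y-z)$ for all $y,z\in V$. This property is local, and it is preserved by suprema and infima which are finite at some point.

\begin{lemma}\label{lemma:terrace}
Every $F$-Lipschitz function $f\colon V\to\R$ is a uniform limit of $F$-Lipschitz functions $g$ with the following property: for each $y\in V$ there is $a\in F$ such that $g-a$ has a local maximum or a local minimum at $y$.
\end{lemma}

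\begin{proof}
We use induction on the cardinality of $F$. If $F=\{a\}$, then $f-a$ is constant. For the inductive step we subtract an element of $F$ from $f$ and from $F$, so that $0\in F$, and we put $F'=F\setminus\{0\}$. Fix $\varepsilon>0$ and positive numbers $\delta_k$, $k\in\mathbb Z$, with $\sum_k\delta_k<\varepsilon/4$.

We define functions $\theta_k\colon V\to[0,\varepsilon]$. Put $\theta_k=0$ if $f\le k\varepsilon$ everywhere, and $\theta_k=\varepsilon$ if $f>k\varepsilon$ everywhere. In the remaining case let
\[ f_k(y)=\inf\{s_{F'}(y-z):f(z)\le k\varepsilon\}. \]
Clearly $f_k\le0$ on $\{f\le k\varepsilon\}$. Since $s_F=\max\{0,s_{F'}\}$, we have $f_k\ge f-k\varepsilon$ on $\{f>k\varepsilon\}$. So $f_k$ is finite and $F'$-Lipschitz. The inductive hypothesis for $F'$ provides a function $g_k$ with $|g_k-f_k|\le\delta_k$, and we set
\[ \theta_k=\min\{\max\{g_k,2\delta_k\},\ \varepsilon-2\delta_k\}. \]
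In all cases $\theta_k$ is $F$-Lipschitz, $\theta_k\le2\delta_k$ on $\{f\le k\varepsilon\}$, and $\theta_k\ge\varepsilon-2\delta_k$ on $\{f\ge(k+1)\varepsilon\}$. Moreover $\theta_k$ is constant on a neighbourhood of each of these two sets. Define
\[ g=\sum_{k\ge0}\theta_k+\sum_{k<0}(\theta_k-\varepsilon). \]

Let $y\in V$ and $j\varepsilon\le f(y)<(j+1)\varepsilon$. The series converge at $y$, and $g(y)$ differs from $j\varepsilon+\theta_j(y)$ by at most $2\sum_k\delta_k$. Hence $|g(y)-f(y)|\le2\varepsilon$. All the $\theta_k$ with $k\ne j$ are constant on a common neighbourhood of $y$, so $g-\theta_j$ is constant there. It follows that $g$ is $F$-Lipschitz. If $g_j$ has been defined and $2\delta_j<g_j(y)<\varepsilon-2\delta_j$, then $g-g_j$ is constant near $y$, and the inductive hypothesis supplies $a\in F'$. Otherwise $\theta_j$ attains its maximum or its minimum at $y$, and we take $a=0$.
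\end{proof}

\begin{proposition}\label{prop:nowhere}
Let $C$ and $T$ be as in Theorem~\ref{th:main}, with $T|_C$ not dentable. Then there is a $C$-Lipschitz function on $X^*$ which is weak$^*$ continuous on bounded sets and nowhere $T^*$-differentiable.
\end{proposition}

\begin{proof}
There are $\varepsilon>0$ and a nonempty set $D\subset C$ such that the image under $T$ of each slice of $D$ has diameter greater than $4\varepsilon$. By the Hahn--Banach theorem,
\begin{equation}\label{eq:bush}
a\in\overline{\conv}\{a'\in D:\norm{Ta'-Ta}\ge2\varepsilon\}\quad\text{for every } a\in D.
\end{equation}
Each instance of~\eqref{eq:bush} involves only countably many points, so we may replace $D$ by a countable subset which still satisfies~\eqref{eq:bush}. Let $A=\overline{\conv}(D)$. For $y\in Y$ put $D_y=\{a\in D:\norm{Ta-y}\ge\varepsilon\}$. Applying~\eqref{eq:bush} to the points of $D\setminus D_y$, we get $A=\overline{\conv}(D_y)$.

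Let $\mathcal L$ be the set of $A$-Lipschitz functions on $X^*$ which are weak$^*$ continuous on bounded sets. It is completely metrisable for the topology of uniform convergence on bounded sets. For $y\in Y$ and $n\in\mathbb N$, let $\mathcal E_{y,n}$ consist of those $f\in\mathcal L$ for which there is $z\in nB_{X^*}$ such that
\begin{equation}\label{eq:flat}
|f(z+T^*w)-f(z)-w(y)|\le\tfrac{\varepsilon}{2}\norm{w}\quad\text{for } w\in Y^*,\ \norm{w}\le1/n.
\end{equation}
This set is closed, by the weak$^*$ compactness of $nB_{X^*}$ and the weak$^*$ continuity of the functions. We claim that its interior is empty.

Let $f\in\mathcal L$. For $z,z'\in X^*$, the number $f(z)-f(z')$ lies in the closure of the interval $\{(z-z')(a):a\in\conv(D_y)\}$. So $f$ can be approximated at any two points by the functions $z\mapsto z(a)+\alpha$ with $a\in\conv(D_y)$ and $\alpha\in\R$. By the lattice form of the Stone--Weierstrass theorem, applied on each ball, $f$ lies in the closure of the lattice generated by those functions. Each member of this lattice is $F$-Lipschitz for some finite $F\subset D_y$, and it factors through the restriction map $X^*\to(\operatorname{span}F)^*$. By Lemma~\ref{lemma:terrace}, $f$ is a limit of functions $g\in\mathcal L$ such that, for each $z\in X^*$, there is $a\in D_y$ for which $g-a$ has a local extremum at $z$.

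If this extremum is a minimum, then
\[ g(z+T^*w)-g(z)-w(y)\ge w(Ta-y) \]
for all small $w$. If it is a maximum, the opposite inequality holds. Since $\norm{Ta-y}\ge\varepsilon$, the function $g$ fails~\eqref{eq:flat} at $z$ in both cases. Thus $g\notin\mathcal E_{y,n}$, and the claim is proved.

Let $Y_0$ be a countable dense subset of $\overline{T(A)}$. By Baire's theorem there is $f\in\mathcal L$ outside all the sets $\mathcal E_{y,n}$ with $y\in Y_0$ and $n\in\mathbb N$. Suppose that $w\mapsto f(z+T^*w)$ has a Fr\'echet derivative $q\in Y^{**}$ at $0$. On $B_{Y^*}$, $q$ is a uniform limit of weak$^*$ continuous difference quotients, so $q\in Y$. Moreover $w(q)\le s_A(T^*w)$ for all $w\in Y^*$, so $q\in\overline{T(A)}$. If $y\in Y_0$ and $\norm{y-q}<\varepsilon/4$, then $f\in\mathcal E_{y,n}$ for large $n$, a contradiction.
\end{proof}

We can now prove the results stated in the introduction.

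\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume (i), let $f$ be as in (ii), and let $H$ be an envelope of $f$. For $\tau>0$ the function $Q_f(x,\cdot,\tau)$ is $C$-Lipschitz, so $H$ is $C$-Lipschitz. On the product of a bounded subset of $(X^*,w^*)$ and the compact interval $[t,Nt]$, the function $(e,\tau)\mapsto Q_f(x,e,\tau)$ is lower semicontinuous. Taking the minimum over $\tau$ and then a supremum preserves lower semicontinuity. Hence $H$ is weak$^*$ lower semicontinuous on bounded sets, and Proposition~\ref{prop:almost} shows that it is almost $T^*$-superdifferentiable. Theorem~\ref{th:reduction} gives (ii). The implication $(ii)\Rightarrow(iii)$ is trivial, and $(iii)\Rightarrow(i)$ is Proposition~\ref{prop:nowhere}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:space}]
Assume (i) and let $f$ be as in (ii). Let $B\subset U$ be a closed ball on which $f$ is $K$-Lipschitz. Since $B$ is weak$^*$ compact, the formula
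\[ \tilde f(z)=\min\{f(z')+K\norm{z-z'}:z'\in B\} \]
defines a weak$^*$ lower semicontinuous $K$-Lipschitz extension of $f|_B$. By Theorem~\ref{th:main}, with $C=KB_X$ and $T$ the identity, $f$ is Fr\'echet differentiable on a dense subset of the interior of $B$. On $B_{X^*}$, a Fr\'echet derivative of $f$ is a uniform limit of weak$^*$ lower semicontinuous functions. Being linear, it is weak$^*$ continuous there, and so it belongs to $X$. This proves (ii), which trivially implies (iii). Finally, $(iii)\Rightarrow(i)$ is Proposition~\ref{prop:nowhere} for the identity and $C=B_X$.
\end{proof}

\section{Consequences and examples}\label{sec:5}

The differentiability points that we have found are numerous enough to control the increments of the function.

\begin{corollary}\label{cor:mean}
Let $C\subset X$ be a nonempty bounded closed convex set with the RNP. Let $f\colon X^*\to\R$ be $C$-Lipschitz and weak$^*$ lower semicontinuous on bounded sets. If $W\subset X^*$ is an open set containing the segment $[z_0,z_1]$, then
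\[ f(z_1)-f(z_0)\le\sup\{f'(z)(z_1-z_0):z\in W,\ f\text{ is Fr\'echet differentiable at } z\}. \]
\end{corollary}

\begin{proof}
We have seen that Theorem~\ref{th:reduction} applies with $S$ the identity. Take $v=z_1-z_0$ and note that $f(z_1)-f(z_0)\le L_{f,W}(v)$.
\end{proof}

For example, let $(K_i)$ be a family of nonempty compact subsets of $C$ and let $\varphi_i\colon K_i\to\R$ be continuous and uniformly bounded. The corollary applies to the max-min value
\[ f(z)=\sup_i\min_{a\in K_i}\big(z(a)-\varphi_i(a)\big),\qquad z\in X^*. \]
When the sets $K_i$ are singletons this function is convex, and its differentiability is the dual form of Stegall's variational principle~\cite{S78}.

The smooth variational principle of Borwein and Preiss~\cite{BP87} produces small Fr\'echet subgradients near almost minimum points, provided that the space has a Fr\'echet smooth norm. For weak$^*$ lower semicontinuous functions, the RNP of the predual is enough.

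\begin{corollary}\label{cor:var}
Let $X$ have the RNP and let $f\colon X^*\to(-\infty,+\infty]$ be weak$^*$ lower semicontinuous and bounded below. Let $\varepsilon,\rho>0$ and suppose that $f(z_0)<\inf f+\varepsilon$. Then there are $z\in X^*$ and $p\in X$ such that $\norm{z-z_0}<2\rho$, $f(z)<\inf f+\varepsilon$, $\norm{p}<2\varepsilon/\rho$ and
\[ \liminf_{h\to0}\frac{f(z+h)-f(z)-h(p)}{\norm{h}}\ge0. \]
\end{corollary}

\begin{proof}
Put $\lambda=\varepsilon/\rho^2$ and $g(y)=\min\{f(z)+\lambda\norm{y-z}^2:z\in X^*\}$. When $y$ ranges over a bounded set, $z$ can be restricted to a fixed weak$^*$ compact ball. So the minimum exists, and on bounded sets $g$ is Lipschitz and weak$^*$ lower semicontinuous. Since $g(z_0)\le f(z_0)$, Theorem~\ref{th:space} gives a point $y$ with $\norm{y-z_0}<\rho$ and $g(y)<\inf f+\varepsilon$ at which $g$ has a Fr\'echet derivative $p\in X$. Let $z$ be a minimiser for $y$. Then $f(z)<\inf f+\varepsilon$ and $\norm{y-z}<\rho$. The increment $g(y+h)-g(y)$ is at most $f(z+h)-f(z)$, which gives the displayed inequality. It is also at most $\lambda(\norm{y+h-z}^2-\norm{y-z}^2)$, which gives $\norm{p}\le2\lambda\norm{y-z}<2\varepsilon/\rho$.
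\end{proof}

Next we return to Asplund spaces. The first assertion below is Preiss's theorem~\cite{P90}. We include it to show how it follows from Theorem~\ref{th:reduction}.

\begin{corollary}
If $Z$ is an Asplund space, then every Lipschitz real function on $Z$ is Fr\'echet differentiable on a dense set. If $Z$ is not Asplund, then some Lipschitz real function on $Z$ is weakly uniformly continuous on bounded sets and nowhere Fr\'echet differentiable.
\end{corollary}

\begin{proof}
If $Z$ is Asplund, then the nonempty bounded subsets of $Z^*$ have weak$^*$ slices of arbitrarily small diameter~\cite{NP75}. Lemma~\ref{lemma:slice}, with $S$ the identity and $A=\{q\in Z^*:q\le L_{H,U}\}$, shows that every Lipschitz function $H$ on $Z$ is almost $S$-superdifferentiable. So Theorem~\ref{th:reduction} applies to all Lipschitz functions.

If $Z$ is not Asplund, then $Z^*$ fails the RNP. Theorem~\ref{th:space} provides a nowhere Fr\'echet differentiable Lipschitz function $f$ on $Z^{**}$ which is weak$^*$ continuous on bounded sets. For $z\in Z$ and $p\in Z^*$, a bound for $|f(z+h)-f(z)-p(h)|$ on $tB_Z$ extends to $tB_{Z^{**}}$ by Goldstine's theorem. Hence $f|_Z$ is the required function.
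\end{proof}

We end with two examples concerning the semicontinuity hypothesis in Theorem~\ref{th:space}. It cannot be dropped, even for convex functions: the seminorm $z\mapsto\limsup_n|z_n|$ on $\ell_\infty=\ell_1^*$ is nowhere G\^ateaux differentiable~\cite{Ph93}. Neither can it be relaxed to membership of the first Baire class on bounded sets. Bourgain and Delbaen~\cite{BD80} constructed a space $X$ with the RNP whose dual is isomorphic to $\ell_1$. Since $X^*$ is separable, its norm open subsets are weak$^*$ $F_\sigma$ sets. Thus every norm continuous function is of the first Baire class for the weak$^*$ topology on each ball. Nevertheless, the equivalent norm on $X^*$ transferred from $\ell_1$ is nowhere Fr\'echet differentiable.

\end{document}
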